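# EF21-P and Shields: Almost-Linear Deterministic Query Complexity for Approximate Submodular Minimization

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the minimization of a submodular function on $n$ elements, with real values in $[-1,1]$, to additive error $\varepsilon$. Randomized methods solve this problem with $\widetilde O(n/\varepsilon^2)$ function evaluations. The deterministic methods known to us need quadratically many, even for constant $\varepsilon$. We give a deterministic method that uses $n^{1+o(1)}$ evaluations whenever $\varepsilon=n^{-o(1)}$, which is optimal up to the factor $n^{o(1)}$. The method is built on the primal error-feedback mechanism EF21-P, which keeps an exact iterate and takes gradients at a compressed copy of it. We choose the compression error so that it confines the large entries of the subgradient to a small set of coordinates. These coordinates are handled recursively, and all others take an explicit step.

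## 1 Submodular Minimization and Randomness

Let $V=\{1,\dots,n\}$. For a set function $f$, write $f(A\mid B):=f(A\cup B)-f(B)$. The function is *submodular* if $f(j\mid A)\ge f(j\mid B)$ whenever $A\subseteq B$ and $j\notin B$. Examples include cut functions of graphs and hypergraphs, matroid ranks and entropies. We want a set $S$ such that
$$f(S)\le \min_{S'\subseteq V}f(S')+\varepsilon. \tag{1}$$
An algorithm accesses $f$ by querying its values. We count queries and assume exact arithmetic.

For $a\in\mathbb R^V$, we write $a(S):=\sum_{j\in S}a_j$. The vector $a_S$ equals $a$ on $S$ and zero elsewhere, and $\lfloor a\rfloor_\Delta$ rounds every entry down to a multiple of $\Delta$. The norm $\|\cdot\|$ is Euclidean, $\Pi$ is the projection onto $[0,1]^V$, and logarithms are binary.

### 1.1 Assumptions

An order $\pi$ of $V$ defines the *greedy vector* $g^\pi$, with entries $g^\pi_j:=f(j\mid\text{predecessors of }j)$. The main results use the first assumption below. The recursion uses the second.

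**Assumption 1.1.** The function $f$ is submodular, $f(\emptyset)=0$, and $|f(S)|\le1$ for all $S$.

**Assumption 1.2.** The function $f$ is submodular, $f(\emptyset)=0$, and $\|g^\pi\|_1\le1$ for all $\pi$.

**Lemma 1.3** (Jegelka & Bilmes, 2011; Hazan & Kale, 2012). *If $f$ satisfies Assumption 1.1, then $f/3$ satisfies Assumption 1.2.*

### 1.2 Query complexity of vanilla subgradient descent

For $p\in\mathbb R^V$, let $g(p)$ be the greedy vector obtained by sorting $p$ in decreasing order, with ties broken by index. The *Lovász extension* $\hat f(p):=\langle g(p),p\rangle$ is convex, and (1) reduces to minimizing it over the cube (Edmonds, 1970; Lovász, 1983).

One subgradient costs $n$ queries. Subgradient descent takes $O(n/\varepsilon^2)$ steps, and a cutting-plane method takes $O(n\log(n/\varepsilon))$ steps (Vaidya, 1996). Both query bounds are quadratic in $n$.

The function $f(S)=\min\{|S|,1\}$ shows where the queries are wasted. Each of its greedy vectors is a unit vector, so a subgradient step spends $n$ queries to move one coordinate.

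### 1.3 Randomized methods

Chakrabarty et al. (2017) replaced full subgradients by sparse random estimates and obtained $\widetilde O(n^{5/3}/\varepsilon^2)$ queries. Hamoudi et al. (2019) improved this to $\widetilde O(n^{3/2}/\varepsilon^2)$, and Axelrod et al. (2020) to $\widetilde O(n/\varepsilon^2)$.

These methods visit $\Omega(n)$ orders and inspect few entries of each greedy vector. Many small entries can together carry most of the vector's mass, and the methods account for them by sampling.

### 1.4 Deterministic methods

For integer values in $[-M,M]$, Chakrabarty et al. (2017) gave a deterministic method with $\widetilde O(nM^3)$ queries. It relies on greedy vectors being $O(M)$-sparse. For real values they can be dense, and rounding the values destroys submodularity.

Work on exact minimization, including Jiang (2022) and the recent paper of Ene & Nguyen (2026), addresses bounds that are at least quadratic. Subquadratic deterministic methods exist for special cases, such as minimum cuts in unweighted graphs (Anand et al., 2025).

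Is randomness needed to solve (1) with a subquadratic number of queries? To our knowledge, this has been open even for constant $\varepsilon$. Table 1 summarizes the known and new bounds.

**Table 1.** Number of queries needed to solve (1). In the last row, $C$ is an absolute constant and $d$ is any integer in $[1,\log n]$.

| Method | # Queries | Limitations |
|---|---|---|
| Subgradient descent | $O(n^2/\varepsilon^2)$ | — |
| Cutting plane (Vaidya, 1996) | $O(n^2\log(n/\varepsilon))$ | — |
| Chakrabarty et al. (2017) | $\widetilde O(nM^3)$ | Integer values in $[-M,M]$ |
| Chakrabarty et al. (2017) | $\widetilde O(n^{5/3}/\varepsilon^2)$ | Randomized |
| Hamoudi et al. (2019) | $\widetilde O(n^{3/2}/\varepsilon^2)$ | Randomized |
| Axelrod et al. (2020) | $\widetilde O(n/\varepsilon^2)$ | Randomized |
| **EF21-P + Shield, cutting plane (new)**, Theorem 5.6 | $\widetilde O(n^{3/2}/\varepsilon^6)$ | — |
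| **EF21-P + Shield, recursive (new)**, Theorem 5.4 | $n^{1+1/d}(C\varepsilon^{-1}\log n)^{22d}$ | — |

## 2 EF21-P: Putting the Compression Error to Use

Gruntkowska et al. (2023) introduced EF21-P, a reparameterization of the error feedback of Seide et al. (2014), to compress the model that a server broadcasts. It reads
$$x^{t+1}=x^t-\eta\nabla f(w^t),\qquad w^{t+1}=w^t+\mathcal C(x^{t+1}-w^t).$$
The gradient is taken at the *shift* $w^t$, while progress is recorded in the exact iterate $x^t$. Compression errors therefore do not accumulate, and $\mathcal C$ may be biased and deterministic.

We use this freedom to choose a compressor that depends on $f$:
$$\mathcal C^t(a):=\lfloor a\rfloor_\Delta+2\Delta(\mathbf 1_{Z^+}-\mathbf 1_{Z^-}). \tag{2}$$
Its error is at most $3\Delta$ in every coordinate. It is thus an absolute-error compressor in the sense of Sahu et al. (2021), whereas the original analysis uses contractive ones.

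The rounding splits $V$ into a few classes of tied elements. The second term puts a small set at the front of each class and another at the back. We call these sets *shields*. They are chosen to take the large positive and the large negative marginal values, so that the remaining entries of the subgradient are small.

The error feedback is necessary here. An explicit subgradient step in our method moves a coordinate by at most $\Delta^3/4$, so a method that stored only the rounded point would lose these steps.

## 3 Contributions

⋄ **Almost-linear deterministic complexity.** For $\varepsilon=n^{-o(1)}$, we solve (1) deterministically with $n^{1+o(1)}$ queries (Theorem 5.4). At least $n-2$ queries are necessary (Proposition 5.5), so this determines the exponent of $n$.

⋄ **Shields that tolerate misplaced elements.** One deterministic pass builds shields that remain effective when an arbitrary small part of them is moved elsewhere (Lemma 5.1). The two-ended scan is inspired by the double greedy method (Buchbinder et al., 2015). The use of many greedy buckets to survive deletions comes from robust maximization of monotone submodular functions (Bogunovic et al., 2017; Mitrović et al., 2017). Our buckets are nested, which permits binary search, and we do not need monotonicity.

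⋄ **A self-reduction with additive error.** We reduce one inexact proximal point step (Rockafellar, 1976) to submodular minimization over the shields alone. The error of the smaller problem enters the final bound with coefficient one (Theorem 5.3). This allows the recursion to be deep.

## 4 The EF21-P + Shield Method

To make the problem class closed under recursion, we minimize
$$F(S):=f(S)+b(S),$$
where $f$ satisfies Assumption 1.2 and $b\in\mathbb R^V$ is known and arbitrary. Put $\hat F(x):=\hat f(x)+\langle b,x\rangle$. The method has two integer parameters, $q\ge4$ and $m\ge1$, which determine
$$\Delta:=\frac1q,\quad \Lambda:=\lfloor\log m\rfloor+2,\quad \theta:=\frac\Lambda m,\quad \eta:=\frac{m}{4\Lambda q^3},\quad \tau:=\frac1{4\Lambda q^5},\quad \rho:=\Delta\tau,\quad T:=\Big\lceil\frac{\Lambda q^4n}{m}\Big\rceil .$$

**Algorithm 1: EF21-P + Shield**

1. Set $x^0=\frac12\mathbf 1$ and $w^{-1}=0$.
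2. For $t=0,\dots,T-1$:
   - (a) Set $\bar x=\Pi(x^t-\eta b)$.
   - (b) Split $V$ into at most $q+1$ classes by the value of $\lfloor\bar x_j\rfloor_\Delta$, and run Algorithm 2 on each class. Let $Z^+$ and $Z^-$ be the unions of the front and the back shields. Put $Z=Z^+\cup Z^-$ and $N=V\setminus Z$.
   - (c) Update the shift, $w^t=w^{t-1}+\mathcal C^t(\bar x-w^{t-1})$, and set $e=w^t-\bar x$.
   - (d) Compute a settled point $v$ (Definition 4.1).
   - (e) Let $y$ be the vector $G(v)_N$, defined below, with each entry clipped to $[-\theta,\theta]$.
   - (f) Set $x^{t+1}=v$ on $Z$ and $x^{t+1}=\Pi(x^t-\eta(b+y))$ on $N$.
3. Return the level set of $\frac1T\sum_{t=1}^Tx^t$, possibly empty, with the smallest value of $F$.

Within one iteration, define
$$\Phi(v):=\frac1q\sum_{k=0}^{q-1}\hat f(v+e+k\tau\mathbf 1_N),\qquad G(v):=\frac1q\sum_{k=0}^{q-1}g(v+e+k\tau\mathbf 1_N),$$
$$\psi(v):=\langle b,v\rangle+\frac1{2\eta}\|v-x^t\|^2,\qquad H:=\Phi+\psi .$$
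The function $\Phi$ is convex with subgradient $G$, and $\bar x$ minimizes $\psi$ over the cube. For $S\subseteq Z$, put
$$v^S:=v_N+(1-\tau)v_Z+\tau\mathbf 1_S .$$

**Definition 4.1.** A point $v\in[0,1]^V$ is *$\delta$-settled* if $v_N=\bar x_N$, $H(v)\le H(\bar x)$, and
$$H(v^S)\ge H(v)-\tau(\delta+3\Delta)\quad\text{for all }S\subseteq Z .$$

If $Z$ is empty, then $\bar x$ is $0$-settled, and we take $v=\bar x$.

**Algorithm 2: Shields of a class $U$**

1. If $m=1$, return two empty sets. Otherwise, start with empty sets $X_1,\dots,X_m$ and $Y_1,\dots,Y_m$.
2. For each $j\in U$ in turn:
   - (a) With respect to the current sets, define the following quantities, which are queried only when needed:
     $$a_j(i)=f(j\mid X_i),\qquad a'_j(i)=-f\big(j\mid V\setminus(Y_i\cup\{j\})\big),\qquad c_j(i)=\max\{a_j(i),a'_j(i),0\}.$$
   - (b) Call $i$ *costly* if $c_j(i-r+1)\ge1/r$ for some $r\in\{1,2,4,\dots\}$ with $r\le i$. If $m$ is not costly, skip $j$.
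   - (c) Otherwise, find the smallest costly index $i_j$ by binary search, together with a corresponding $r$. If $a_j(i_j-r+1)\ge1/r$, add $j$ to $X_1,\dots,X_{i_j}$. If not, add $j$ to $Y_1,\dots,Y_{i_j}$.
3. Return the front shield $X_1$ and the back shield $Y_1$.

The last routine finds a settled point by contracting-point steps, a variant of Frank–Wolfe steps (Doikov & Nesterov, 2023). It also keeps an exact iterate and poses its subproblem at a rounded copy. The rounding makes the subproblem cheap to query.

**Algorithm 3: Recursive computation of a settled point**

1. Set $v=\bar x$.
2. Set $p=\lfloor v^\emptyset+e\rfloor_\rho$. For $S\subseteq Z$ and $j\in Z$, define
$$f'(S)=\frac1{q\tau}\sum_{k=0}^{q-1}\Big(\hat f(p+k\tau\mathbf 1_N+\tau\mathbf 1_S)-\hat f(p+k\tau\mathbf 1_N)\Big),\qquad b'_j=\frac{\psi(v^{\{j\}})-\psi(v^\emptyset)}\tau .$$
3. Recursively find a set $S\subseteq Z$ that minimizes $f'(S)+b'(S)$ to additive error $\delta$.
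4. If $H(v^S)\le H(v)-\rho$, set $v=v^S$ and go to line 2. Otherwise, return $v$.

## 5 Analysis

The analysis rests on two lemmas. The first says that a shield of size $m$ keeps the other entries below $\theta\approx(\log m)/m$, and that each misplaced shield element adds at most $2\theta$ to the total excess.

**Lemma 5.1.** *Let Assumption 1.2 hold. Algorithm 2 uses $O(\Lambda^2|U|)$ queries and returns disjoint sets $X,Y\subseteq U$ with $|X|+|Y|\le m$. Put $R:=U\setminus(X\cup Y)$. Let $D\subseteq X\cup Y$, and let $\pi$ be any order of $V$ in which $X\setminus D$ precedes $R$ and $Y\setminus D$ follows $R$. Then*
$$\sum_{j\in R}\big(|g^\pi_j|-\theta\big)_+\le2\theta|D| .$$

The second says that averaging over one common displacement of $N$ makes the subgradient on $N$ insensitive to small moves of $Z$. It uses the monotonicity of greedy vectors that also underlies the method of Chakrabarty et al. (2017).

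**Lemma 5.2.** *Let Assumption 1.2 hold. If $v'_N=v_N$ and $\|v'-v\|_\infty\le\tau$, then $\|G(v')_N-G(v)_N\|_1\le4\Delta$.*

Together they give the convergence theorem.

**Theorem 5.3.** *Let Assumption 1.2 hold, and suppose that line 2(d) always produces a $\delta$-settled point. Then Algorithm 1 returns a set $S$ with*
$$F(S)\le\min F+\delta+\frac{18}q .$$

The method makes about $n/m$ iterations, and each leaves a subproblem on $|Z|\le2qm$ elements. The total size of the subproblems is therefore $n$, up to factors polynomial in $q$ and $\Lambda$.

### 5.1 The recursive method

Our main result follows by using Algorithm 1 as its own subroutine.

**Theorem 5.4.** *There is an absolute constant $C\ge2$ such that the following holds. Let Assumption 1.1 hold, $n\ge2$ and $\varepsilon\in(0,1)$. For every integer $d\in[1,\log n]$, a deterministic algorithm solves (1) with at most*
$$n^{1+1/d}\Big(\frac{C\log n}{\varepsilon}\Big)^{22d}$$
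*queries. In particular, with $\lambda:=\log(C\varepsilon^{-1}\log n)$, it suffices to make $n\cdot2^{O(\sqrt{\lambda\log n}+\lambda)}$ queries.*

For constant $\varepsilon$, the bound is $n\cdot2^{O(\sqrt{\log n\log\log n})}$. It is $n^{1+o(1)}$ whenever $\varepsilon=n^{-o(1)}$. Apart from forming the query sets, the method only sorts vectors and does coordinatewise arithmetic.

Linear lower bounds for submodular minimization are well known (Harvey, 2008). We record a version for our normalization, which shows that the exponent of $n$ is optimal.

**Proposition 5.5.** *For every $\varepsilon<1$, a deterministic algorithm that solves (1) under Assumption 1.1 makes at least $n-2$ queries on some input.*

### 5.2 Higher accuracy

For polynomially small $\varepsilon$, it can be better to avoid recursion and compute the settled point by a cutting-plane method.

**Theorem 5.6.** *Under Assumption 1.1, a deterministic algorithm solves (1) with $\widetilde O(n^{3/2}/\varepsilon^6)$ queries.*

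This is subquadratic for $\varepsilon\ge n^{-c}$, for any constant $c<1/12$.

## 6 Limitations and Future Work

Our bounds improve on the deterministic state of the art, but they do not match the randomized bound $\widetilde O(n/\varepsilon^2)$. Each level of recursion costs a factor polynomial in $\varepsilon^{-1}\log n$, and we have not optimized its exponent. We do not know whether $n\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$ queries suffice deterministically. Our results give no improvement for exact minimization.

## A Useful Facts

**Lovász extension** (Edmonds, 1970; Lovász, 1983). For all $p\in\mathbb R^V$, we have $\hat f(p)=\max_\pi\langle g^\pi,p\rangle$. Hence $g(p)$ is a subgradient at $p$, and under Assumption 1.2,
$$|\hat f(p)-\hat f(p')|\le\|p-p'\|_\infty. \tag{3}$$
Writing $\{p>\ell\}:=\{j:p_j>\ell\}$, we also have
$$\hat f(p')-\hat f(p)=\int_{\mathbb R}\big(f(\{p'>\ell\})-f(\{p>\ell\})\big)\,d\ell. \tag{4}$$
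In particular, if $p$ has $k$ distinct entries, then $\hat f(p)$ can be computed with $k$ queries. For $x\in[0,1]^V$, we get $\hat F(x)=\int_0^1F(\{x>\ell\})\,d\ell$, so some level set of $x$ has value at most $\hat F(x)$.

**Greedy vectors.** Suppose that every element of $B$ precedes every element of $A$ in $\pi$. Submodularity and telescoping give
$$g^\pi(A)\le f(A\mid B). \tag{5}$$

**Quadratics.** Let $\chi$ be a quadratic function with Hessian $I/\eta$. For all $u$ and $z$,
$$\frac{\chi((1-\tau)z+\tau u)-\chi(z)}\tau=\chi(u)-\chi(z)-\frac{1-\tau}{2\eta}\|u-z\|^2. \tag{6}$$
If $z$ minimizes $\chi$ over a convex set that contains $u$, then
$$\chi(u)\ge\chi(z)+\frac1{2\eta}\|u-z\|^2. \tag{7}$$

**Parameters.** The definitions in Section 4 give
$$\eta\theta=\frac{\Delta^3}4,\qquad q\tau\le\Delta,\qquad \frac{\tau\cdot2qm}{2\eta}=\Delta,\qquad \frac n{8\eta T}\le\Delta. \tag{8}$$

## B Proof of Lemma 5.1

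Every marginal value is an entry of some greedy vector, so it lies in $[-1,1]$. If $m=1$, then $\theta=2$ and the claim is immediate. Assume $m\ge2$. The quantities $a_j,a'_j,c_j$ always refer to the moment at which $j$ is processed.

**Queries.** At all times, $X_1\supseteq\dots\supseteq X_m$ and $Y_1\supseteq\dots\supseteq Y_m$. By submodularity, $a_j(i)$, $a'_j(i)$ and $c_j(i)$ are nondecreasing in $i$. If $i<m$ is costly, then so is $i+1$, with the same $r$. The binary search is therefore valid. It makes $O(\Lambda)$ tests, each with $O(\Lambda)$ queries.

**Size.** Fix $i$. Order $V$ by listing first $X_i$ in the order of insertion, then $V\setminus(X_i\cup Y_i)$, and then $Y_i$ in the reverse order of insertion. The resulting greedy vector has entries $a_j(i)$ on $X_i$ and $-a'_j(i)$ on $Y_i$. Summing Assumption 1.2 over $i$ gives
$$\sum_{i=1}^m\Big(\sum_{j\in X_i}|a_j(i)|+\sum_{j\in Y_i}|a'_j(i)|\Big)\le m .$$
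By monotonicity, an inserted element $j$ contributes at least $1/r$ at each of the $r$ indices $i_j-r+1,\dots,i_j$. Hence $|X|+|Y|\le m$.

**Total cost of one element.** Suppose that $i$ is not costly for $j$. Let $r\le i$ be a power of two, and let $s\le i$ lie in $[r,2r)$. Then
$$c_j(i-s+1)\le c_j(i-r+1)<1/r .$$
Each of these at most $\Lambda-1$ ranges of $s$ contributes at most $1$, so $\sum_{i'\le i}c_j(i')\le\Lambda-1$. Apply this with $i=m$ for a skipped element. For an inserted element, apply it with $i=i_j-1$ and use $c_j(i_j)\le1$. We obtain
$$\sum_{i=1}^mc_j(i)\le\Lambda\quad(j\in R),\qquad\quad \sum_{i=1}^{i_j}c_j(i)\le\Lambda\quad(j\in X\cup Y). \tag{9}$$

**Positive entries.** From now on, $X_i$ and $Y_i$ denote the final sets. Let $A:=\{j\in R:g^\pi_j>\theta\}$. Fix $i$, and put $B:=X_i\setminus D$. We use three consequences of submodularity.

First, the set that defined $a_j(i)$ is contained in $X_i$, so
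$$f(A\cup X_i)\le f(X_i)+\sum_{j\in A}a_j(i).$$

Second, $f(X_i)=\sum_{j\in X_i}a_j(i)$. Adding the elements of $B$ in the order of insertion gives $f(B)\ge\sum_{j\in B}a_j(i)$. Thus
$$f(X_i)\le f(B)+\sum_{j\in D\cap X_i}a_j(i).$$

Third, add the elements of $D\cap X_i$ to $A\cup B$ one at a time. Every intermediate set is disjoint from $Y_i$, so the marginal value of $j$ is at least $-a'_j(i)$. Thus
$$f(A\cup B)\le f(A\cup X_i)+\sum_{j\in D\cap X_i}a'_j(i).$$

The set $B\subseteq X\setminus D$ precedes $A$. Combining (5) with these three inequalities, we get
$$g^\pi(A)\le f(A\mid B)\le\sum_{j\in A}c_j(i)+2\sum_{j\in D\cap X_i}c_j(i).$$
We average over $i\in\{1,\dots,m\}$ and apply (9). This gives $g^\pi(A)\le\theta|A|+2\theta|D\cap X|$, that is,
$$\sum_{j\in R}(g^\pi_j-\theta)_+\le2\theta|D\cap X| .$$

**Negative entries.** The function $f^\circ(S):=f(V\setminus S)-f(V)$ is submodular, and its greedy vector for the reverse of $\pi$ is $-g^\pi$. At the moment when $j$ is processed,
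$$a'_j(i)=f^\circ(j\mid Y_i),\qquad a_j(i)=-f^\circ\big(j\mid V\setminus(X_i\cup\{j\})\big).$$
The previous argument therefore applies to $f^\circ$, with the roles of $X$ and $Y$ exchanged. It gives $\sum_{j\in R}(-g^\pi_j-\theta)_+\le2\theta|D\cap Y|$. Adding the two bounds completes the proof. ∎

## C Proof of Lemma 5.2

For $k\in\mathbb Z$, let $g^{(k)}:=g(v+e+k\tau\mathbf 1_N)$. Fix $j\in N$. The order within $N$ is the same at all points considered in this proof. For $l\in Z$, whether $l$ precedes $j$ at a point $p$ is a nondecreasing function of $p_l-p_j$.

Replacing $v$ by $v'$ changes this difference by at most $\tau$, and increasing $k$ by one decreases it by exactly $\tau$. By submodularity,
$$g^{(k-1)}_j\le g_j(v'+e+k\tau\mathbf 1_N)\le g^{(k+1)}_j .$$
The same bounds hold with $v$ in place of $v'$. Averaging over $k=0,\dots,q-1$ shows that $G_j(v')$ and $G_j(v)$ lie in a common interval of length
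$$\frac1q\Big(g^{(q)}_j+g^{(q-1)}_j-g^{(0)}_j-g^{(-1)}_j\Big).$$
By Assumption 1.2, these lengths sum over $j\in N$ to at most $4/q$. ∎

## D Proof of Theorem 5.3

Let $S^*$ minimize $F$, and put $x^*:=\mathbf 1_{S^*}$. We begin with a bound for one iteration.

**Lemma D.1.** *Under the assumptions of Theorem 5.3,*
$$\hat F(x^{t+1})-F(S^*)\le\frac{\|x^t-x^*\|^2-\|x^{t+1}-x^*\|^2}{2\eta}+\delta+17\Delta .$$

*Proof.* **The compression error.** By induction, $w^{t-1}\in\Delta\mathbb Z^V$. Hence (2) gives
$$w^t=\lfloor\bar x\rfloor_\Delta+2\Delta(\mathbf 1_{Z^+}-\mathbf 1_{Z^-}),$$
so the errors of earlier iterations cancel. For $0\le k<q$, we have $0\le k\tau<\Delta$ by (8), and therefore $\|e+k\tau\mathbf 1_N\|_\infty\le3\Delta$. By (3),
$$|\Phi(u)-\hat f(u)|\le3\Delta\quad\text{for all }u. \tag{10}$$

**The clipping error.** Using (7), then $H(v)\le H(\bar x)$, and then (3), we get
$$\frac1{2\eta}\|v-\bar x\|^2\le\psi(v)-\psi(\bar x)\le\Phi(\bar x)-\Phi(v)\le1 .$$
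Hence the set $D:=\{j\in Z:|v_j-\bar x_j|>\Delta\}$ has at most $2\eta/\Delta^2$ elements.

Fix $0\le k<q$ and a class with rounded value $\ell$. At the point $v+e+k\tau\mathbf 1_N$, the coordinates of this class are

- in $[\ell,\ell+\Delta)$ on $N$,
- at least $\ell+\Delta$ on $Z^+\setminus D$,
- at most $\ell-\Delta$ on $Z^-\setminus D$.

Thus Lemma 5.1 applies to the class and its part of $D$. We sum over the classes and average over $k$. Since $s\mapsto(|s|-\theta)_+$ is convex, (8) gives
$$\|G(v)_N-y\|_1=\sum_{j\in N}\big(|G_j(v)|-\theta\big)_+\le2\theta|D|\le\frac{4\theta\eta}{\Delta^2}=\Delta. \tag{11}$$

**Separating $Z$ from $N$.** Let $v':=v^{S^*\cap Z}$. Then $v'_N=v_N$, $\|v'-v\|_\infty\le\tau$, and
$$(1-\tau)v+\tau x^*=v'+\tau(x^*-\bar x)_N .$$
Convexity of $\Phi$ and the subgradient inequality at $v'$ give
$$(1-\tau)\Phi(v)+\tau\Phi(x^*)\ge\Phi(v')+\tau\langle G(v')_N,x^*-\bar x\rangle .$$
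By Lemma 5.2 and (11), $\|G(v')_N-y\|_1\le5\Delta$. Since $\|x^*-\bar x\|_\infty\le1$, we obtain
$$\Phi(x^*)-\Phi(v)\ge\frac{\Phi(v')-\Phi(v)}\tau+\lang y,x^*-\bar x\rangle-5\Delta. \tag{12}$$

**The coordinates in $Z$.** The function $\psi$ is separable. Write $\psi=\psi_Z+\psi_N$, where each part depends only on its own coordinates. Since $v$ is $\delta$-settled,
$$\frac{\Phi(v')-\Phi(v)}\tau\ge-\frac{\psi_Z(v')-\psi_Z(v)}\tau-\delta-3\Delta .$$
We apply (6) and recall that $v=x^{t+1}$ on $Z$. By Lemma 5.1, $|Z|\le(q+1)m\le2qm$, so (8) gives $\frac\tau{2\eta}\|(v-x^*)_Z\|^2\le\Delta$. Therefore
$$\frac{\Phi(v')-\Phi(v)}\tau\ge\psi_Z(x^{t+1})-\psi_Z(x^*)+\frac1{2\eta}\|(x^{t+1}-x^*)_Z\|^2-\delta-4\Delta. \tag{13}$$

**The coordinates in $N$.** On $N$, the point $x^{t+1}$ minimizes $\psi_N+\langle y,\cdot\rangle$ over the cube. The projection is nonexpansive in each coordinate, so
$$\|(x^{t+1}-\bar x)_N\|_\infty\le\eta\theta\le\Delta .$$
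Also $\|y\|_1\le\|G(v)\|_1\le1$. By (7),
$$\langle y,x^*-\bar x\rangle\ge\psi_N(x^{t+1})-\psi_N(x^*)+\frac1{2\eta}\|(x^{t+1}-x^*)_N\|^2-\Delta. \tag{14}$$

**Combining the bounds.** Substituting (13) and (14) into (12) gives
$$\Phi(v)+\psi(x^{t+1})+\frac1{2\eta}\|x^{t+1}-x^*\|^2\le\Phi(x^*)+\psi(x^*)+\delta+10\Delta .$$
By (10), $\Phi(x^*)\le f(S^*)+3\Delta$. By (10), (3) and $\|x^{t+1}-v\|_\infty\le\Delta$, we have $\Phi(v)\ge\hat f(x^{t+1})-4\Delta$. Finally,
$$\psi(x^{t+1})\ge\langle b,x^{t+1}\rangle,\qquad \psi(x^*)=b(S^*)+\frac1{2\eta}\|x^t-x^*\|^2 .$$
The lemma follows. ∎

We average Lemma D.1 over $t$. Since $\|x^0-x^*\|^2=n/4$, convexity and (8) give
$$\hat F\Big(\frac1T\sum_{t=1}^Tx^t\Big)-F(S^*)\le\frac n{8\eta T}+\delta+17\Delta\le\delta+18\Delta .$$
The returned level set has value at most that of the averaged point. This proves Theorem 5.3. ∎

## E Proofs of the Query Bounds

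We first check that the subproblems belong to the same class as the original problem.

**Lemma E.1.** *Let $f$ satisfy Assumption 1.2, and let $p\in\mathbb R^V$. Then*
$$\phi(S):=\frac{\hat f(p+\tau\mathbf 1_S)-\hat f(p)}\tau,\qquad S\subseteq Z,$$
*satisfies Assumption 1.2 on the ground set $Z$.*

*Proof.* Put $P_\ell:=\{p>\ell\}$ and $U_\ell:=\{\ell-\tau<p\le\ell\}$. Then $\{p+\tau\mathbf 1_S>\ell\}=P_\ell\cup(S\cap U_\ell)$. By (4),
$$\phi=\frac1\tau\int_0^\tau\phi_s\,ds,\qquad \phi_s(S):=\sum_{\ell\in s+\tau\mathbb Z}f(S\cap U_\ell\mid P_\ell).$$
Each $\phi_s$ is submodular and vanishes at $\emptyset$.

For fixed $s$, the sets $U_\ell$ with $\ell\in s+\tau\mathbb Z$ partition $V$, and $P_\ell$ is the union of those with larger index. Given an order of $Z$, order $V$ by listing these sets by decreasing $\ell$. Within each set, list the elements of $Z$ first, in the given order. The greedy vector of $\phi_s$ is then the restriction to $Z$ of a greedy vector of $f$. Its $\ell_1$ norm is at most $1$, and averaging over $s$ preserves this bound. ∎

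**Lemma E.2.** *Suppose that a deterministic algorithm solves every instance satisfying Assumption 1.2 on at most $2qm$ elements, with any linear term, to error $\delta$ using at most $Q'$ queries. Then Algorithm 3 returns a $\delta$-settled point, and Algorithm 1 uses $O(\Lambda^2q^{13}T(n+Q'))$ queries.*

*Proof.* By Lemma E.1, the function $f'$ is an average of functions satisfying Assumption 1.2, so the recursive call is valid. We have $v^S=v^\emptyset+\tau\mathbf 1_S$. By (3) and the separability of $\psi$, there is a number $c$, independent of $S$, such that
$$\big|H(v^S)-c-\tau\big(f'(S)+b'(S)\big)\big|\le\rho .$$
The set $S$ found in line 3 therefore satisfies $H(v^S)\le H(v^{S'})+\tau\delta+2\rho$ for every $S'\subseteq Z$. When the routine stops, $H(v^S)>H(v)-\rho$, and hence
$$H(v^{S'})\ge H(v)-\tau\delta-3\rho=H(v)-\tau(\delta+3\Delta).$$
The iterates stay in the cube, their coordinates in $N$ never change, and $H$ never increases. Thus the output is $\delta$-settled.

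On the cube, $\psi(v)\ge\psi(\bar x)$ and $\Phi(v)\ge\Phi(\bar x)-1$. Each accepted step decreases $H$ by at least $\rho$. So there are at most $1/\rho+1=O(\Lambda q^6)$ recursive calls.

The entries of the points in the definition of $f'$ are multiples of $\rho$ that lie in $[-1,2]$. One value of $f'$ therefore costs $O(q/\rho)=O(\Lambda q^7)$ queries to $f$. The test in line 4 costs at most $2qn$ queries.

In each iteration of Algorithm 1, the shields cost another $O(\Lambda^2n)$ queries, and $G(v)$ costs $qn$. The final rounding costs $n$. Adding these counts proves the bound. ∎

**Proof of Theorem 5.4.** By Lemma 1.3, it suffices to minimize $f/3$ to error $\varepsilon/3$. Set
$$q:=\lceil54d/\varepsilon\rceil,\qquad K:=\lceil n^{1/d}\rceil\ge2 .$$
For $i=1,\dots,d$, let $\mathcal A_i$ be Algorithm 1 with $m=K^{i-1}$, applied to ground sets with at most $2qK^i$ elements.

In $\mathcal A_1$, the shields are empty, so no recursion is needed. For $i\ge2$, we have $|Z|\le2qK^{i-1}$, and Algorithm 3 calls $\mathcal A_{i-1}$. By Theorem 5.3, Lemma E.2 and induction, $\mathcal A_i$ has error at most $18i/q$. Since $n\le K^d$, the algorithm $\mathcal A_d$ applies to $V$, and its error is at most $\varepsilon/3$.

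Let $Q_i$ be the worst-case number of queries of $\mathcal A_i$, with $Q_0:=0$. At every level, $\Lambda=O(\log n)$ and $T\le2\Lambda q^5K$. Lemma E.2 gives
$$Q_i\le PK\,(2qK^i+Q_{i-1})$$
for some $P\ge2$ with $P=O(q^{18}\log^3n)$. Dividing by $K^i$ and unrolling the recursion, we get
$$Q_d\le2qK^{d+1}(P+\dots+P^d)\le2^{d+3}\,q\,P^d\,n^{1+1/d}.$$
Since $q=O(\varepsilon^{-1}\log n)$, this proves the first bound.

For the second bound, take $d:=\max\{1,\lfloor\sqrt{(\log n)/\lambda}\rfloor\}$. Then $(\log n)/d\le2\sqrt{\lambda\log n}$ and $d\lambda\le\sqrt{\lambda\log n}+\lambda$. ∎

**Proof of Proposition 5.5.** Suppose that the algorithm makes at most $n-3$ queries on the zero function and returns $S$. There is a nonzero vector $a$ orthogonal to $\mathbf 1_V$, to $\mathbf 1_S$, and to the indicator vectors of all queried sets. Scale it so that $\|a\|_1=2$.

The function $f(A):=a(A)$ satisfies Assumption 1.1 and has minimum $-1$. It gives the same answers as the zero function, so the algorithm again returns $S$. But $f(S)=0$, which violates (1). ∎

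**Proof of Theorem 5.6.** We use the following result of Vaidya (1996). Suppose that the values of a convex function on $[0,1]^k$ lie in an interval of length $B\ge\rho$. Then a deterministic method minimizes it to error $\rho$ with $O(k\log(2kB/\rho))$ evaluations of the function and a subgradient.

Run Algorithm 1 on $f/3$ with $b=0$, $q:=\lceil54/\varepsilon\rceil$ and $m:=\lceil\sqrt n/q\rceil$. In line 2(d), minimize $H$ over the coordinates in $Z$ to error $\rho$, keeping $v_N=\bar x_N$. Take the better of the resulting point and $\bar x$. This point is $0$-settled, so Theorem 5.3 gives error at most $\varepsilon/3$.

We may take $B=1+|Z|/(2\eta)\le1+4\Lambda q^4$. Each of the $q$ points in the definition of $\Phi(v)$ has at most $|Z|+q+1$ distinct entries, and only the $Z$-coordinates of the subgradient are needed. One evaluation therefore costs $O(q(|Z|+q))=O(q^2m)$ queries. One iteration of Algorithm 1 costs $\widetilde O(qn+q^3m^2)$ queries.

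If $q\le\sqrt n$, this is $\widetilde O(qn)$, and $T=\widetilde O(q^5\sqrt n)$. If $q>\sqrt n$, then $m=1$ and $Z$ is empty, so the total is $O(Tqn)=O(q^5n^2)$. In both cases the total is $\widetilde O(q^6n^{3/2})$. ∎
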